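\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gr}{G}
\DeclareMathOperator{\Uni}{U}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Hom}{Hom}
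\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\wgt}{wt}
\DeclareMathOperator{\id}{id}

\title{Quasi-morphisms on contactomorphism groups,\\ toric manifolds and flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\labelenumi}{(\roman{enumi})}
\maketitle

\begin{abstract}
Let $V$ be a prequantization space over a product of a toric manifold and any number of complex partial flag manifolds. We prove that the universal cover of the identity component of its contactomorphism group admits a nonzero monotone homogeneous quasi-morphism whenever the base is not dominated by lines. The base need not be monotone; for instance, it suffices that the Euler class be divisible. For monotone bases we give a complete classification: such a quasi-morphism exists if and only if $V$ is orderable, and the only exceptions are the primitive bundles over $\C P^n$ and $\Gr_2(\C^{2n+1})$. The proofs use a version of Givental's nonlinear Maslov index attached to a $p$-adic point of the Lie algebra of a torus.
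\end{abstract}

\section{Introduction and results}

Quasi-morphisms on contactomorphism groups are known for rather few contact manifolds. Zapolsky \cite{Z}, extending his work with Borman \cite{BZ}, constructed one for a particular prequantization space over a monotone product $N\times\prod_i\Gr_2(\C^{2n_i})$, where $N$ is an even toric manifold. Here we treat all prequantization spaces over
\begin{equation}\label{eqn:base}
M=N\times F_1\times\dots\times F_a\,,\qquad a\geq0\,,\quad \dim M>0\,,
\end{equation}
where $N$ is any closed connected symplectic toric manifold, possibly a point, and each $F_i$ is a manifold of partial flags in some $\C^n$, with a $\Uni(n)$-invariant K\"ahler form. In the monotone case we decide exactly when a monotone quasi-morphism exists. In the non-monotone case we construct one outside an explicit exceptional class.

\subsection{Basic notions and the results}

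Our terminology follows \cite{BZ,Z}. Contact manifolds are closed and cooriented. A quasi-morphism on a group is a nonzero real function $\mu$ such that $\mu(g^k)=k\mu(g)$ for $k\in\Z$ and $\mu(gg')-\mu(g)-\mu(g')$ is bounded. Write $\wt\phi_h\in\wt\Cont_0(V)$ for the class of the isotopy generated by a contact Hamiltonian $h\colon[0,1]\times V\to\R$. Put $\wt\phi\preceq\wt\psi$ if $\wt\phi^{-1}\wt\psi=\wt\phi_h$ for some $h\geq0$. If $\preceq$ is a partial order, $V$ is called orderable \cite{EP}. A quasi-morphism $\mu$ on $\wt\Cont_0(V)$
\begin{itemize}
\item is monotone if it respects $\preceq$;
\item is continuous if $h\mapsto\mu(\wt\phi_h)$ is $C^0$-continuous;
\item has the vanishing property if $\mu(\wt\phi_h)=0$ whenever all the $h_t$ are supported in a set $U$ with $\psi(U)\cap\ol U=\varnothing$ for some $\psi\in\Cont_0(V)$.
\end{itemize}
If it has all three properties, we say that it is of \emph{Givental type}.

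Let $M$ be as in \eqref{eqn:base}, with the product form $\omega$, and assume that $e=[\omega]/2\pi$ is an integral class. Its prequantization space $V$ is the principal circle bundle over $M$ with a connection form of curvature $\omega$, which serves as the contact form. We call $e$ the Euler class. The manifold $M$ is monotone if $c_1=c_1(M)$ is a positive multiple of $e$.

A class $A\in H_2(M;\R)$ is \emph{movable} if it pairs nonnegatively with the toric divisors of $N$ and the Schubert divisors of the $F_i$. Both $e$ and $c_1$ are positive on nonzero movable classes. We say that $M$ is \emph{dominated by lines} if the maximum of $c_1(A)/e(A)$ over such classes is attained along a single ray, and this ray contains an integral class $A$ with $e(A)=1$.

\begin{thm}\label{thm:main}
Let $M$ be as in \eqref{eqn:base} and let $V$ be its prequantization space. If $M$ is not dominated by lines, then $\wt\Cont_0(V)$ admits a quasi-morphism of Givental type.
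\end{thm}

\begin{rem}\label{rem:cases}
The hypothesis holds in each of the following cases.
\begin{enumerate}
\item The class $e$ is divisible by an integer $\geq2$.
\item $M$ is monotone and $b_2(M)\geq2$, since then $c_1/e$ is constant.
\item The moment polytope $\Delta$ of $N$, scaled so as to represent $e$, has lattice width at least $2$ (or $N$ is a point), and $e\geq2$ on every Schubert curve of every $F_i$.
\end{enumerate}
To see (iii), write $\Delta=\{\ell_j\geq0\}$ with $\ell_j=\langle\cdot,\nu_j\rangle+a_j$ and $\nu_j$ primitive. An integral movable class of $N$ with $e=1$ is a relation $\sum A_j\ell_j\equiv1$ with integers $A_j\geq0$, and it forces $0\leq\ell_j\leq1$ on $\Delta$ for some $j$. An example covered by (iii), but by neither (i) nor (ii), is $S^2\times S^2$ with $e=(2,3)$.
\end{rem}

\begin{thm}\label{thm:monotone}
If $M$ is as in \eqref{eqn:base} and is monotone, the following are equivalent:
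\begin{enumerate}
\item $\wt\Cont_0(V)$ admits a quasi-morphism of Givental type;
\item $V$ is orderable;
\item $V$ is not the bundle with primitive Euler class over $\C P^n$ or over $\Gr_2(\C^{2n+1})$.
\end{enumerate}
\end{thm}

In particular, every prequantization space over a monotone toric manifold, other than the standard sphere, carries such a quasi-morphism. So does every prequantization space over $\Gr_k(\C^n)$ with $3\leq k\leq n-3$. The consequences of such a quasi-morphism established in \cite{BZ} and \cite[Section 1.1]{Z} now apply.

\begin{coroll}
In the setting of Theorem \ref{thm:main}, and in the non-exceptional cases of Theorem \ref{thm:monotone}, $V$ is orderable, and the Fraser--Polterovich--Rosen and Shelukhin norms on $\wt\Cont_0(V)$ are stably unbounded. If $M$ is toric, $V$ has a nondisplaceable pre-Lagrangian toric fiber. \qed
\end{coroll}

Both theorems rest on a criterion for contact reductions of spheres. Let a compact connected Lie group $G$ act unitarily on $E=\C^D$, with quadratic moment map $\Phi$. Let $S\subset E$ be the unit sphere, and suppose that $Y=\Phi^{-1}(0)\cap S$ is nonempty and $G$ acts freely on it. The Liouville form then induces a contact form on $Y/G$. Let $\T\subset G$ be a maximal torus, let $\Lambda=\Hom(S^1,\T)$, and let $\chi_1,\dots,\chi_D\in\Lambda^*$ be the weights of $E$. For a field $\F$ and a point $x\in\Lambda\otimes\F$ at which no weight vanishes, define
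$$q_x\colon\Lambda\to\F^\times\,,\qquad q_x(\lambda)=\prod_j\chi_j(x)^{\chi_j(\lambda)}\,.$$

\begin{thm}\label{thm:criterion}
Suppose that $R$ is a discrete valuation ring of characteristic zero and $x\in\Lambda\otimes R$ satisfies the following conditions.
\begin{enumerate}
\item No weight of $E$ and no root of $G$ vanishes at $x$.
\item The homomorphism $q_x$ takes values in $R^\times$ and equals $1$ on the coroots.
\item Some $\chi_j(x)$ is not a unit.
\end{enumerate}
Then $\wt\Cont_0(Y/G)$ admits a quasi-morphism of Givental type.
\end{thm}

\subsection{Discussion}

The constructions closest to ours are the following.
\begin{itemize}
\item Givental's nonlinear Maslov index for $\R P^{2n-1}$ \cite{G1}; see also \cite{BS}.
\item Its reductions to one prequantization space over each even monotone toric manifold \cite{BZ}, and over products of these with Grassmannians $\Gr_2(\C^{2n})$ \cite{Z}.
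\item The index of Granja, Karshon, Pabiniak and Sandon for lens spaces \cite{GKPS}. By reduction it covers a prequantization space over each monotone toric manifold whose facet conormals have a divisible sum.
\end{itemize}
The problem of treating the other Grassmannians is raised in \cite[Section 1.2]{Z}. Theorem \ref{thm:monotone} settles it. The non-orderability in that theorem is not new: we quote it from \cite{EKP,HS,BJ}.

Albers, Shelukhin and Zapolsky have announced a Floer-theoretic approach over monotone bases, with quasi-morphisms for lens spaces (see \cite{Z}). The relevance of non-invertibility of the Euler class in quantum cohomology comes from their work and from that of Bae, Kang and Kim \cite{BKK}, which already gives orderability in a number of monotone cases. Tervil \cite{T} obtained translated points over monotone toric bases from Givental's torus-equivariant generating functions \cite{G2}. Cant, Kilgore and Zhang \cite{CKZ} proved orderability for certain finite quotients, including non-primitive bundles over aspherical bases.

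We keep Givental's overall scheme, with generating functions in the style of Th\'eret \cite{Th}, and we descend by the argument of \cite{BZ}. The new point is to work only with $G$-equivariant contactomorphisms of the sphere. Their generating functions are $\T$-invariant, so the $\Z_2$-index can be replaced by a Fadell--Rabinowitz type index attached to $x$. The rigidity of the reduction locus, which is the obstacle identified in \cite{Z}, then follows from condition (ii). The ordered covers in that step resemble the twisted generating functions of \cite{ACGK}. The equations for $x$ are the familiar relations of Batyrev's ring and of the quantum cohomology of flag manifolds. Adding redundant coordinates, as we do in Section \ref{ss:bundle}, is a device used by Woodward \cite{W}.

We do not settle the case of non-monotone bases dominated by lines. Some hypothesis is needed there. For instance, the Segre variety $\C P^k\times\C P^l$ with $k\neq l$ has positive dual defect, so its prequantization space is not orderable, by the results quoted in Section \ref{ss:monotone}.

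\section{Preliminaries}

In this section $G,E,\T,R,x$ are as in Theorem \ref{thm:criterion}. Let $K$ be the fraction field of $R$, let $\varpi$ be a uniformizer, and normalize the valuation by $\val\varpi=1$.

\subsection{Equivariant chains}\label{ss:chains}

For a locally compact semialgebraic set $X$, let $C_*(X)$ be the complex of semialgebraic Borel--Moore chains with coefficients in $R$; compare \cite[Section 9.2]{KS}. Thus $C_k(X)$ is the direct limit of the groups $H_k^{BM}(A\setminus B;R)$ over closed semialgebraic sets $B\subset A\subset X$ with $\dim B<k$ and $\dim A\leq k$. This complex is bounded and torsion-free, and it computes Borel--Moore homology. Local coefficients may also be used.

There are four operations on chains: proper push-forward, restriction to an open set, cross product, and pull-back under a map which is locally a projection with oriented manifold fibers. In pull-backs we orient the base first. These operations are induced by operations on homology groups, so functoriality and base change hold on the chain level. A chain whose support is mapped to a set of smaller dimension is pushed to zero.

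For $X'\subset X$ closed, the sequence $0\to C(X')\to C(X)\to C(X\setminus X')\to0$ is exact. For a finite open cover $\{X_r\}$, the \v Cech complex $\bigoplus_IC(X_I)$, where $X_I=\bigcap_{r\in I}X_r$, is a resolution of $C(X)$. Indeed, in each degree it splits into augmented cochain complexes of simplices, one for each atom of the cover.

The complex $C(\T)$ is a graded commutative algebra, acting on $C(X)$ for every semialgebraic $\T$-space $X$. Each $\lambda\in\Lambda$ defines a $1$-cycle $[\lambda]$. Write $x=\sum x_k\lambda_k$, put $\xi=\sum x_k[\lambda_k]$, and define
$$h(X)=H\big(C(X),\,d=\partial-\xi\big)\,.$$
This is a $\Z_2$-graded $R$-module, namely the small Cartan model of equivariant homology evaluated at $x$. Equivariant push-forwards, restrictions and pull-backs commute with $d$. We need five facts.

\smallskip
(H1) \emph{Comparison with $\partial$.} The double complex given by $\partial$ and $\xi$ has bounded diagonals. Hence $h(X)$ is finitely generated, and a quasi-isomorphism for $\partial$ which commutes with $\xi$ is a quasi-isomorphism for $d$. If $X$ is an invariant convex open set in a real representation, then $h(X)=R\cdot[X]$.

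(H2) \emph{Independence of the expression for $x$.} Two choices of $\xi$ differ by an $R$-linear combination of cycles $[\lambda]+[\lambda']-[\lambda+\lambda']$. Such a cycle is $\partial\tau$, for a $2$-chain $\tau$ in a subtorus of dimension at most $2$. For dimension reasons $\tau^2=\tau\,\partial\tau=0$. So for $a\in R$, multiplication by the unit $1+a\tau$ intertwines $\partial-\xi$ and $\partial-\xi-a\,\partial\tau$. This isomorphism fixes the chains supported on fixed points.

(H3) \emph{K\"unneth formula.} By (H1), the cross product is a quasi-isomorphism from $C(X)\otimes C(X')$ to $C(X\times X')$, for the product action of two tori. For $\T\times\T$ and the point $(x,x)$, (H2) identifies the target with the complex of the diagonal action. Since $R$ is a principal ideal domain, we obtain an isomorphism $h(X)\otimes h(X')\cong h(X\times X')$ modulo torsion. If $o\in X'$ is a fixed point, it sends $\sigma\otimes[o]$ to the class $\sigma$ on $X\times\{o\}$.

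(H4) \emph{Euler classes.} In a complex line of weight $\chi$ we have $d[\R_+]=\chi(x)[\C]-[0]$. Consequently $[0]=\eu(W)[W]$ in $h(W)$ for a complex representation $W$, where $\eu(W)$ is the product of the values of its weights at $x$.

(H5) \emph{Localization.} Suppose that $X$ maps equivariantly to a circle on which $\T$ acts by a character $\chi$ with $\chi(x)\neq0$. Then $h(X)$ is torsion. To see this, write $\T=S^1\times\T'$, where $\T'$ is the identity component of $\ker\chi$. If $X'$ is a fiber of the map, then $S^1\times X'\to X$ is an equivariant finite covering. The module $h(S^1)$ is torsion, hence so is $h(S^1\times X')$ by (H3). Finally, pull-back followed by push-forward is multiplication by the degree of the covering, which is nonzero in $R$.

\subsection{The index}

Let $W$ be a sum of weight lines of $E$, with repetitions allowed, and put $\wgt W=\val\eu(W)$. By a \emph{cone} we mean a nonempty closed semialgebraic subset $Z\subset W$ which is invariant under $\T$ and under scaling by $\R_{\geq0}$. Stratify $Z\setminus0$ by the first nonzero coordinate. By (H5), $h(Z\setminus0)$ is torsion. Hence $h(Z)/\text{torsion}\cong R$, and $[0]$ is nonzero in this module. Define $\ind Z$ to be the valuation of $[0]$. Then:
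\begin{itemize}
\item $\ind W=\wgt W$, by (H4);
\item $\ind(Z\times Z')=\ind Z+\ind Z'$, by (H3);
\item $\ind Z\leq\ind Z'$ if there is a proper equivariant semialgebraic map $Z\to Z'$ fixing $0$.
\end{itemize}
For a continuous $\T$-invariant function $F$ on $W$, positively homogeneous of degree $2$, put
$$\ind F=\max\{\ind Z\,|\,Z\text{ is a cone and }F>0\text{ on }Z\setminus0\}\,.$$

\begin{lemma}\label{lemma:index}
\begin{enumerate}
\item If there is a continuous equivariant map $\{F>0\}\to\{F'>0\}$, then $\ind F\leq\ind F'$. In particular this holds if $F\leq F'$.
\item $\ind(F\oplus F')=\ind F+\ind F'$.
\item For an invariant complex subspace $W_0$, we have $0\leq\ind F-\ind F|_{W_0}\leq\wgt(W/W_0)$.
\item The index of a Hermitian form is $\wgt W^+$, where $W^+$ is its positive eigenspace.
\item If $F$ is $C^1$ and has no nonzero critical points, then $\ind F'=\ind F$ for all $F'$ which are sufficiently $C^0$-close to $F$ on the unit sphere.
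\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $F$ be positive on $Z\setminus0$. On the unit vectors of $Z$, approximate the map by a polynomial map, and average it over $\T$. Its radial extension is a proper semialgebraic map onto a cone on which $F'$ is positive away from $0$.

(ii) Products of cones give the inequality $\geq$. Conversely, let $F\oplus F'>2\epsilon(|w|^2+|w'|^2)$ on $Z\setminus0$. Choose a continuous, invariant, $2$-homogeneous semialgebraic function $f$ with $F-2\epsilon|w|^2\leq f\leq F-\epsilon|w|^2$, and choose $f'$ similarly. The map
$$(w,w')\mapsto\big(\max(f(w),0)\,w,\ \max(f'(w'),0)\,w'\big)$$
is homogeneous and does not vanish on $Z\setminus0$. So it maps $Z$ properly to $\{f\geq0\}\times\{f'\geq0\}$.

(iii) The first inequality is clear. If $F>0$ on $Z\setminus0$, then by compactness the same is true of $F|_{W_0}\oplus C|\cdot|^2$, on $W_0\oplus W_0^\perp$, for large $C$. Now apply (ii).

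(iv) Apply (i) to the inclusion of $W^+$ and to the projection onto it.

(v) By Euler's identity, $0$ is a regular value of $F$ on the unit sphere. For small $\epsilon$, the flow of an invariant pseudo-gradient on the sphere maps $\{F>-\epsilon\}$ into $\{F>\epsilon\}$. Now apply (i).
\end{proof}

\subsection{Generating functions}

We identify contactomorphisms of $S$ with $\R_+$-equivariant symplectomorphisms of $E\setminus0$, extended by $0\mapsto0$. Contact Hamiltonians become $2$-homogeneous functions $H$, with flow $\dot z=i\nabla H$. All maps and Hamiltonians here are $G$-equivariant, respectively $G$-invariant. Call $\phi$ \emph{nondegenerate} if it has no nonzero fixed point. Call it \emph{small} if it lies in a fixed sufficiently small $C^1$-neighborhood of the identity.

A small $\phi$ has a unique $2$-homogeneous $C^1$ generating function $f$, determined by
$$\phi(z)-z=i\nabla f(w)\,,\qquad w=\tfrac12(z+\phi(z))\,.$$
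Along a path of small maps, the Hamilton--Jacobi equation reads $\partial_tf_t(w)=H_t(\phi_t(z))$. The rotation $e^{i\theta}$ has generating function $\tan(\theta/2)|w|^2$. A small unitary map $g$ has a Hermitian generating function $f_g$, obtained by applying this formula on each eigenspace.

A \emph{word} is a sequence $\boldsymbol\phi=(\phi_1,\dots,\phi_m)$ of small maps, with $m$ even. Let $f_k$ be the generating function of $\phi_k$, and let $f_0=0$. Put $\Omega(u,v)=\frac12\langle u,iv\rangle$, using the Euclidean product. For $v=(v_0,\dots,v_m)\in E^{m+1}$, put $v_{-1}=v_m$ and $w_k=\frac12(v_{k-1}+v_k)$. Define
\begin{equation}\label{eqn:gf}
F_{\boldsymbol\phi}(v)=\sum_{k=0}^m\big(f_k(w_k)+\Omega(v_{k-1},v_k)\big)\,,\qquad \iota(\boldsymbol\phi)=\ind F_{\boldsymbol\phi}-\tfrac m2\wgt E\,.
\end{equation}
Since $m+1$ is odd, the $w_k$ are linear coordinates. The gradient of $F_{\boldsymbol\phi}$ with respect to $w_k$ is $\nabla f_k(w_k)+i(v_k-v_{k-1})$. So the critical points are the sequences with $v_k=\phi_k(v_{k-1})$ and $v_m=v_0$.

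\begin{lemma}\label{lemma:words}
\begin{enumerate}
\item Placing two identity maps at the beginning of a word does not change $\iota$.
\item For a concatenation, $|\iota(\boldsymbol\phi\boldsymbol\phi')-\iota(\boldsymbol\phi)-\iota(\boldsymbol\phi')|\leq3\wgt E$.
\item The number $\iota$ is constant along continuous families of words with nondegenerate products.
\item If $m>0$ and all letters equal $e^{i\theta/m}$, with $\theta\geq0$, then $\iota=\lceil\theta/2\pi\rceil\wgt E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $u,u'$ are the two new variables, the function changes by
$$\Omega(v_m,u)+\Omega(u,u')+\Omega(u',v_0)-\Omega(v_m,v_0)=\Omega(u'-v_m,v_0-u)\,.$$
So after a linear change of variables we have added a direct summand $\Omega$. This is a nondegenerate Hermitian form on $E\oplus E$ whose positive eigenspace is isomorphic to $E$.

(ii) The restriction of $F_{\boldsymbol\phi\boldsymbol\phi'}$ to $\{v_0=v_m=0\}$ is $F_{\boldsymbol\phi}|_{v_0=v_m=0}\oplus F_{\boldsymbol\phi'}|_{v'_0=0}$. Apply items (ii) and (iii) of Lemma \ref{lemma:index}.

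(iii) This follows from Lemma \ref{lemma:index}(v).

(iv) For $\theta=0$ we have $\iota=0$ by (i). The Hermitian form $F_{\boldsymbol\phi}$ increases with $\theta$. It is degenerate exactly for $\theta\in2\pi\Z$. There its kernel is isomorphic to $E$, and its $\theta$-derivative is positive definite on the kernel.
\end{proof}

\section{Proofs}

We prove Theorem \ref{thm:criterion} in Section \ref{ss:qm}. In Section \ref{ss:bundle} we present $V$ as a reduction of a sphere, and in the last two subsections we find the point $x$.

\subsection{Constructing the quasi-morphism}\label{ss:qm}

\subsubsection{The equivariant group}

Let $\cG$ be the group of homotopy classes, with fixed endpoints, of paths of $G$-equivariant contactomorphisms of $S$ starting at the identity. A partition of $[0,1]$ into an even number of possibly degenerate intervals is \emph{fine} for a path $\phi_t$ if $\phi_t\phi_s^{-1}$ is small whenever $s\leq t$ lie in one interval. A fine partition gives a word.

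Suppose that the endpoint of the path is nondegenerate. Then $\iota$ depends only on the class of the path. Indeed, one passes from a fine partition to its union with another by adding pairs of points at $0$ and sliding them into place. Also, a single partition is fine for all paths in a given homotopy. So items (i) and (iii) of Lemma \ref{lemma:words} apply.

For any $\phi$, the map $e^{i\theta}\phi$ is nondegenerate for almost all $\theta$. To see this, consider the argument of the Hermitian product $(\phi(z),z)$. Since $\phi$ preserves the Liouville form, this function is critical at every point with $\phi(z)=e^{-i\theta}z$, and Sard's theorem applies. Appending two letters $e^{i\theta/2}$ to a word changes $\iota$ by at most $4\wgt E$. Thus the values of $\iota$ on any two words representing the same element of $\cG$ differ by at most $8\wgt E$.

By Lemma \ref{lemma:words}, the formula $\mu(\wt\phi)=\lim_k\iota(\boldsymbol\phi^k)/k$ therefore defines a homogeneous quasi-morphism on $\cG$, with
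\begin{equation}\label{eqn:normalization}
\mu(\wt\phi_{\epsilon|z|^2})=\tfrac\epsilon\pi\wgt E\,.
\end{equation}
Condition (iii) of Theorem \ref{thm:criterion} says that $\wgt E>0$.

For a path generated by a nonnegative Hamiltonian, all $f_k$ are nonnegative, so $\iota\geq0$. The classes of such paths form a conjugation-invariant semigroup. If $\wt\phi^{-1}\wt\psi$ lies in it, so does $\wt\phi^{-k}\wt\psi^k$ for $k>0$, and hence $\mu(\wt\phi)\leq\mu(\wt\psi)$. So $\mu$ is monotone. In particular, $H\leq H'$ implies $\mu(\wt\phi_H)\leq\mu(\wt\phi_{H'})$.

Next, fix $H$ and $k$. For small $|\epsilon|$, the element $\wt\phi_H^{-k}\wt\phi^k_{H+\epsilon|z|^2}$ is generated by a Hamiltonian bounded in absolute value by $|z|^2$: use the path obtained by varying $\epsilon$. Hence $|\mu(\wt\phi_{H+\epsilon|z|^2})-\mu(\wt\phi_H)|\leq C/k$, with $C$ independent of $k$. Together with monotonicity, this shows that $\mu$ is continuous.

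\subsubsection{Rigidity of the reduction locus}

Identify $\mfg^*$ with $\mfg$ by an invariant inner product, and let $H_0(z)=|\Phi(z)|^2/|z|^2$. The following is the main step.

\begin{prop}\label{prop:key}
We have $\mu(\wt\phi_{H_0})=0$.
\end{prop}

The action of $G$ on $E$ is faithful. Let $B\subset G$ be a conjugation-invariant neighborhood of $1$ whose closure consists of small maps. We take it so that $g\mapsto\operatorname{pr}_\mfg(g-1)$ identifies it, equivariantly and semialgebraically, with an open ball in $\mfg$. For even $m>0$ put
$$\cP=B^m\,,\qquad W=E^{m+1}\,,\qquad \pi\colon\cP\to G\,,\quad\pi(g_1,\dots,g_m)=g_m\cdots g_1\,.$$
The map $\pi$ is a submersion. The torus $\T$ acts on $\cP$ by conjugation. We regard $\cP$ as a convex open subset of $\mfg^m$, whose origin is the identity word $\mathbf 1$. For $\gamma\in\cP$, let $Q_\gamma$ be the Hermitian form \eqref{eqn:gf} of the word $\gamma$, and put
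$$\cZ=\{(\gamma,v)\in\cP\times W\,|\,Q_\gamma(v)\leq0\}\,.$$

\begin{lemma}\label{lemma:cycle}
There is a constant $C$ with the following property. For every $m$ there is a class $\sigma\in h(\cZ)$ whose image in $h(\cP\times W)\cong R$ has valuation $C+\frac m2\wgt E$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:key}, assuming Lemma \ref{lemma:cycle}]
The functions $\Phi$ and $|z|$ are conserved by the flow of $H_0$. So this flow is
$$\phi_t(z)=e^{-it\rho(z)}\exp(tX(z))z\,,\qquad X=2\Phi/|z|^2\,,\quad\rho=2|\Phi|^2/|z|^4\geq0\,.$$
Fix a small $t>0$ and let $f$ be the generating function of $\phi_t$. If $\phi_t(z)=uz$ with $u$ unitary and small, Euler's identity gives $f(w)=\frac12\langle\nabla f(w),w\rangle=f_u(w)$ at $w=\frac12(z+uz)$. Since $\rho\geq0$, we get
$$f(w)\leq f_{g(w)}(w)\,,\qquad g(w)=\exp(tX(z))\,.$$
Here $g\colon E\setminus0\to B$ is continuous, equivariant and homogeneous of degree $0$.

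Let $F$ be the function \eqref{eqn:gf} of the word with $m$ letters $\phi_t$, and let $Z$ be a cone with $F>0$ on $Z\setminus0$. On the unit vectors of $Z$ consider the map $v\mapsto(g(w_1),\dots,g(w_m))$, with its $k$-th entry cut off to the center of $B$ where $w_k$ is very close to $0$. Approximating it by an equivariant polynomial map, we obtain a semialgebraic equivariant map $v\mapsto\gamma(v)\in\cP$ with $Q_{\gamma(v)}(v)>0$. Extend it to $Z$ by $\gamma(rv)=\min(r,1)\gamma(v)$.

Choose $\epsilon>0$ so that the closed $\epsilon$-neighborhood of $\gamma(Z)$ lies in $\cP$, and so that $Q_{\gamma'}(v)\geq\epsilon|v|^2$ whenever $v\in Z$, $|v|\geq1$ and $|\gamma'-\gamma(v)|\leq\epsilon$. Let $O\subset\mfg^m$ be the open $\epsilon$-ball about the origin. Consider the equivariant map
$$\big\{((\gamma',v'),v)\in\cZ\times Z\,\big|\,\gamma'-\gamma(v)\in O\big\}\to O\times W\,,\qquad((\gamma',v'),v)\mapsto(\gamma'-\gamma(v),\,v'-v)\,.$$
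It is proper. Indeed, if $v'-v$ is bounded and $|v|\geq1$, then $0\geq Q_{\gamma'}(v')\geq\epsilon|v|^2-C'|v|$, which bounds $v$.

Cross product with $\sigma$, restriction and push-forward therefore define a homomorphism $h(Z)\to h(O\times W)\cong R$. It kills torsion and sends $[0]$ to the image of $\sigma$. Hence $\ind Z\leq C+\frac m2\wgt E$. So $\iota\leq C$ for all $m$, and $\mu(\wt\phi_{tH_0})\leq0$. Since $H_0\geq0$ and $t$ may be taken to be the reciprocal of an integer, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:cycle}]
We build a \v Cech cycle over $\T$ which does not depend on $m$, and then pull it back to $\cZ$.

\smallskip
\emph{Step 1: a cycle over the torus.} Write $E=\bigoplus\C_j$, where $\C_j$ has weight $\chi_j$. Put $\zeta(s)=e^{-2i\arctan s}$ and fix $0<s_0<\dots<s_D<\frac12$. The open sets
$$U_r=\{g\in\T\,|\,\zeta(s_r)\text{ is not an eigenvalue of }g\}$$
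contain $1$ and cover $\T$. For $r\leq r'$, let $E_{rr'}\to U_r\cap U_{r'}$ be the bundle whose fiber over $g$ is the sum of the lines $\C_j$ on which $g$ acts by $\zeta(s)$ with $s_r<s<s_{r'}$. It is a product over each component. For nonempty $I\subset\{0,\dots,D\}$, let $E_I$ be the restriction of $E_{\min I,\max I}$ to $U_I$.

Let $\cR$ be the local system of free $R$-modules of rank one on $\T$ whose sections are the locally constant functions $a$ on $\mft$ with $a(X+2\pi\lambda)=q_x(\lambda)^{-1}a(X)$. By condition (ii) of Theorem \ref{thm:criterion}, it is well defined and extends to $G$, since $\pi_1(G)$ is the quotient of $\Lambda$ by the coroots. The formula
$$a_r(X)=\prod_j\chi_j(x)^{-\lfloor(\chi_j(X)+2\arctan s_r)/2\pi\rfloor}$$
defines a nowhere vanishing section of $\cR\otimes K$ over $U_r$, and
\begin{equation}\label{eqn:transition}
a_r=\eu(E_{rr'})\,a_{r'}\qquad\text{for }r\leq r'\,.
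\end{equation}

Put $\cD_I=C(E_I;\cR)$, with differential $d$. For $I\subset J$, define $\cD_I\to\cD_J$ by restricting to $U_J$, pulling back under the coordinate projection $E_{\min I,\max J}\to E_I$, and pushing forward under the inclusion $E_{\min I,\max J}\subset E_J$. By base change these maps are compatible with composition. So we have a total \v Cech complex $\cD=\bigoplus_I\cD_I$.

We claim that $\cD\otimes K$ has a cycle whose component in each $\cD_{\{r\}}\otimes K$ is $a_r[U_r]$. The diagonal torus of $\Uni(E)$ acts fiberwise on all the $E_I$, compatibly with the maps above, and $\T$ acts through it. By (H2) we may therefore replace $\xi$ by $\sum_j\chi_j(x)[\lambda_j]$, where $\lambda_j$ rotates $\C_j$ alone. This does not affect the components $\cD_{\{r\}}$, on which the action is trivial.

Now consider the chains $a[U]\times\prod_jc_j$. Here $U$ is a component of $U_I$, $a$ is a section of $\cR\otimes K$ over $U$, the index $j$ runs over the lines in $E_I|_U$, and $c_j$ is one of $[\C]$, $[\R_+]$, $[0]$. These chains span a subcomplex of $\cD\otimes K$. Send such a chain to the constant function
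$$\frac{a}{a_{\min I}}\prod_j\varepsilon_j(c_j)\quad\text{on }U\,,\qquad\text{where }\ \varepsilon_j[\C]=1\,,\quad\varepsilon_j[\R_+]=0\,,\quad\varepsilon_j[0]=\chi_j(x)\,.$$
By (H4), for each $I$ this is a quasi-isomorphism onto the space of locally constant $K$-valued functions on $U_I$. By \eqref{eqn:transition}, it turns the maps $\cD_I\to\cD_J$ into restrictions. So our subcomplex maps quasi-isomorphically to the \v Cech complex of the cover $\{U_r\}$ with coefficients in the constant sheaf $K$. A cycle lifting the class of $1$ proves the claim.

Multiplying by some $\varpi^{C_0}$, we obtain a cycle $z\in\cD$, which we fix once and for all.

\smallskip
\emph{Step 2: negative subbundles.} For real $s$, the form $Q_\gamma+s|w_0|^2$ is \eqref{eqn:gf} with $f_0$ replaced by the generating function of $\zeta(s)^{-1}$. So its kernel is
$$N_s(\gamma)=\{v\,|\,v_k=g_kv_{k-1}\text{ for }k\geq1\,,\ v_m=\zeta(s)v_0\}\,.$$
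The map $v\mapsto v_0$ identifies this space with the $\zeta(s)$-eigenspace of $\pi(\gamma)$. Define
$$\beta_\gamma(v)=|w_0|^2+\delta\Big(\sum_{k=1}^m|v_k-g_kv_{k-1}|^2+|\eta(\pi(\gamma))v_0|^2\Big)\,,$$
where $\eta(u)=\max(0,-\operatorname{Re}u)$ is applied by functional calculus. For $\delta>0$ this form is positive definite: if it vanishes on $v$, then $\pi(\gamma)v_0=-v_0$ and $\eta(\pi(\gamma))v_0=0$, whence $v=0$. The term in parentheses vanishes on $N_s(\gamma)$ for $|s|<1$, so $N_s(\gamma)\subset\ker(Q_\gamma+s\beta_\gamma)$ for these $s$.

We claim that if $\delta$ is small, depending on $m$, then
\begin{equation}\label{eqn:pencil}
\ker(Q_\gamma+s\beta_\gamma)=N_s(\gamma)\qquad\text{for all }\gamma\in\cP\text{ and }s\in[0,\tfrac12]\,.
\end{equation}
The form $|w_0|^2$ is definite on each $N_s(\gamma)$. Therefore the zeros of $\det(Q_\gamma+s|w_0|^2)$ are real, and each has multiplicity $\dim N_s(\gamma)$. Those in $(-1,1)$ are zeros of $\det(Q_\gamma+s\beta_\gamma)$ of at least the same multiplicity. Take a disk whose diameter is a real interval between $[0,\frac12]$ and $(-1,1)$, with endpoints that are not zeros. By Rouch\'e's theorem, for small $\delta$ the two determinants have equally many zeros in this disk, locally uniformly in $\gamma\in\ol\cP$. Compactness of $\ol\cP$ gives \eqref{eqn:pencil}.

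Over $\pi^{-1}(U_r)$ define
$$L_r(\gamma)=\bigoplus_{s>s_r}\ker(Q_\gamma+s\beta_\gamma)\,.$$
By \eqref{eqn:pencil}, $Q_\gamma+s_r\beta_\gamma$ is nondegenerate there, so $L_r$ is an equivariant semialgebraic vector bundle. The form $Q_\gamma$ is negative on it. For $r\leq r'$,
$$L_r=L_{r'}\oplus\bigoplus_{s_r<s<s_{r'}}N_s\cong L_{r'}\oplus\pi^*E_{rr'}\,.$$
This gives equivariant maps $\theta_I\colon L_{\min I}|_{\pi^{-1}(U_I)}\to E_I$. Each is a complex vector bundle projection followed by a base change of $\pi$, so chains can be pulled back under it. For $I\subset J$, the preimage of $E_{\min I,\max J}$ under $\theta_J$ is $L_{\min I}$, and on it $\theta_I$ is $\theta_J$ followed by the coordinate projection.

\smallskip
\emph{Step 3: the class $\sigma$.} Since $\cR$ extends to $G$ and $\cP$ is contractible, $\pi^*\cR$ is trivial. We trivialize it by evaluating sections at $X=0$ over $\mathbf 1$. Let $\cZ'\subset\cZ$ be the closed subset lying over $\pi^{-1}(\T)$, and cover it by the parts $\cZ'_r$ lying over the sets $\pi^{-1}(U_r)$. Pull-back under $\theta_I$, followed by push-forward under $L_{\min I}\subset\cZ'_I$, is a chain map $\cD_I\to C(\cZ'_I)$. By the end of Step 2 and base change, these maps commute with the \v Cech differentials.

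So $z$ gives a class in $h(\cZ')$, and we let $\sigma$ be its image in $h(\cZ)$. Since $a_0(0)=1$, the restriction of $\sigma$ over a small ball $O$ about $\mathbf 1$ is $\pm\varpi^{C_0}[L_0]$.

Near $\mathbf 1$, the submanifold $\pi^{-1}(\T)$ is a graph over its tangent space, whose normal space is $\mfg/\mft$. Likewise $L_0(\gamma)$ is a graph over $L_0(\mathbf 1)$. Straightening these graphs equivariantly and using (H4), we find that for small $O$
$$[L_0]=\pm\prod_{\alpha>0}\alpha(x)\cdot\eu\big(W/L_0(\mathbf 1)\big)\,[O\times W]\,,$$
where the product is over the positive roots. By \eqref{eqn:pencil}, $L_0(\mathbf 1)$ is a maximal negative subspace of $Q_{\mathbf 1}$. By the proof of Lemma \ref{lemma:words}(i), the quotient $W/L_0(\mathbf 1)$ is isomorphic to $E^{m/2+1}$. The lemma thus holds with
$$C=C_0+\sum_{\alpha>0}\val\alpha(x)+\wgt E\,,$$
which is finite by condition (i) of Theorem \ref{thm:criterion}.
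\end{proof}

\subsubsection{Reduction}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that an invariant Hamiltonian $H$ vanishes on $Y$. For every $\epsilon>0$ there is an integer $n$ with $|H|\leq\epsilon|z|^2+nH_0$. The flows of $|z|^2$ and $H_0$ commute, and $\mu$ is additive on commuting elements. So monotonicity, \eqref{eqn:normalization} and Proposition \ref{prop:key} give $\mu(\wt\phi_H)=0$.

Equivariant contact isotopies preserve $Y$ and descend to $Y/G$, with Hamiltonians given by restriction. Using an invariant tubular neighborhood and a cut-off function, choose a positive linear operator extending functions on $Y/G$ to invariant functions on $S$. It shows that the homomorphism $\cG\to\wt\Cont_0(Y/G)$ is onto.

Let a path $\phi_t$ represent an element of the kernel. Choose a null-homotopy of its reduction with fixed endpoints. Extending the Hamiltonians in the direction of the homotopy, we lift it to a homotopy of $\phi_t$ with fixed endpoints. The resulting path reduces to the constant path, so its Hamiltonian vanishes on $Y$. Hence $\mu$ vanishes on the kernel.

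A homogeneous quasi-morphism which vanishes on a normal subgroup descends to the quotient. The descended quasi-morphism is nonzero by \eqref{eqn:normalization}. The extension operator shows that it is monotone and continuous.

For the vanishing property, by continuity we may assume that $h$ is supported in a compact set displaced by some element of $\Cont_0(Y/G)$. Lift this element to $\wt\psi\in\cG$. Its endpoint $\psi$ displaces an invariant neighborhood in $S$ of the preimage of that compact set. Extend $h$ to an invariant $H$ with compact support in this neighborhood. After composing $\psi$ with a small rotation $e^{i\theta}$, we may assume that $\psi$ is nondegenerate and still displaces the support of $H$. Then $\psi\phi$ is nondegenerate for every $\phi$ supported there. By Lemma \ref{lemma:words}(iii), the value of $\iota$ on $\wt\psi\wt\phi_H^k$ does not depend on $k$. Therefore $\mu(\wt\phi_H)=0$.
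\end{proof}

\subsection{Construction of the prequantization bundle}\label{ss:bundle}

We first write $M=\Phi^{-1}(e)/G$ for a unitary representation $E$ of a compact connected group $G$. Both are products over the factors of $M$. In this presentation $\Phi^{-1}(0)=\{0\}$, and $G$ acts freely on $\Phi^{-1}(e)$. The group $H^2(M;\Z)$ is the character group of $G$, so $H_2(M;\Z)=\pi_1(G)$, and $c_1=\sum_j\chi_j$. For each factor we also define, over an algebraically closed field $\F$, the \emph{solutions} $x\in\Lambda\otimes\F$ with a given \emph{parameter} $q\colon H_2(M;\Z)\to\F^\times$.

\smallskip
\emph{The toric factor.} We use Delzant's construction for the polytope $\{\ell_j=\langle\cdot,\nu_j\rangle+a_j\geq0\}$, with $a_j\in\Z$. Here $E=\C^d$, and $G$ is the torus with lattice $\Lambda=\{\lambda\in\Z^d\,|\,\sum\lambda_j\nu_j=0\}$. The weights $\chi_j$ are the coordinates and represent the toric divisors, and $e=\sum a_j\chi_j$. A solution is a point $x$ with nonzero coordinates such that $q_x=q$.

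\smallskip
\emph{A flag factor.} For flags of type $0=k_0<k_1<\dots<k_r<k_{r+1}=n$, take
$$E=\bigoplus_{i=1}^r\Hom(\C^{k_i},\C^{k_{i+1}})\,,\qquad G=\prod_{i=1}^r\Uni(k_i)\,.$$
We choose the action so that the weights are $x^i_a-x^{i+1}_b$, where $x^i_1,\dots,x^i_{k_i}$ are the coordinates on the $i$-th Cartan subalgebra and $x^{r+1}_b=0$ for $1\leq b\leq n$. The Schubert divisors are the characters $\sigma_i=\sum_ax^i_a$. The dual basis consists of the Schubert curves $B_i$, and $c_1(B_i)=d_i:=k_{i+1}-k_{i-1}$. Put $q_i=q(B_i)$ and $P_i(y)=\prod_a(y-x^i_a)$, so that $P_0=1$ and $P_{r+1}=y^n$. A solution is a point $x$ such that
\begin{equation}\label{eqn:flag}
P_{i+1}=\Theta_iP_i+(-1)^{k_{i-1}}q_iP_{i-1}\,,\qquad i=1,\dots,r\,,
\end{equation}
for some monic polynomials $\Theta_i$. Since the $q_i$ are nonzero, consecutive $P_i$ are coprime, which means that no weight vanishes at $x$. Evaluating \eqref{eqn:flag} at $x^i_a$ gives $q_x=q$.

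We also consider \eqref{eqn:flag} when some $q_i$ vanish. If all of them do, each $P_i$ divides $y^n$, so $x=0$. The equations are weighted homogeneous, so it follows that the variety $\mathcal V$ of tuples $(q,P_1,\dots,P_r)$ satisfying them is finite over the affine space of the $q_i$.

\begin{lemma}\label{lemma:regular}
In characteristic zero, the tuples with all $P_i$ square-free form a dense Zariski open subset of $\mathcal V$.
\end{lemma}
\begin{proof}
We may work over $\C$. In terms of $P_1$, the $\Theta_i$ and the $q_i$, the variety $\mathcal V$ is cut out by $n$ equations in $n+r$ variables. By finiteness, every component dominates the $q$-space. So it suffices to find one $q$ over which all the $P_i$ are square-free in every tuple. By finiteness again, this is an open condition on $q$.

For $r=1$, $P_1$ divides $y^n-q_1$, so any $q_1\neq0$ will do. For $r>1$, choose by induction suitable nonzero $q_1,\dots,q_{r-1}$ for flags of type $(k_1,\dots,k_{r-1})$ in $\C^{k_r}$. At $q_r=0$ we have $P_r=y^{k_r}$. Hence $P_1,\dots,P_{r-1}$ are square-free and $P_{r-1}(0)\neq0$. These properties persist for small $q_r\neq0$. Then $P_r$ divides $y^n\pm q_rP_{r-1}(y)$, and the substitution $y=q_r^{1/n}y'$ shows that this polynomial is square-free.
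\end{proof}

Let $\ol\Z_p$ be the valuation ring of $\ol\Q_p$. Call a solution $x\in\Lambda\otimes\ol\Z_p$ for $M$ \emph{good} if there is $\tau>0$ with
$$\val\circ\, q=\tau e\qquad\text{and}\qquad\val e(x)\geq\tau\,.$$

\begin{prop}\label{prop:good}
If there is a good solution for some prime $p$, then $\wt\Cont_0(V)$ admits a quasi-morphism of Givental type.
\end{prop}
\begin{proof}
Goodness is an open condition in the $p$-adic topology, and dense Zariski open sets of varieties over $\ol\Q_p$ are dense in this topology. By Lemma \ref{lemma:regular}, we may thus assume that no root of $G$ vanishes at $x$.

Put $G'=G\times S^1$ and $E'=E\oplus\C^2$. Let $G'$ act on $\C^2$ with weights $-e-\epsilon$ and $\epsilon$, where $\epsilon$ is the standard character of $S^1$. The zero set of the moment map consists of the triples $(z,u,u')$ with $|u|=|u'|$ and $\Phi(z)=\frac12|u|^2e$. Away from the origin we have $u\neq0$. So we can rescale the corresponding set $Y'$ in the unit sphere to have $|u|^2=2$, without changing the reduced contact structure. This identifies $Y'$ with $\Phi^{-1}(e)\times S^1\times S^1$. The action is free, and
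$$Y'/G'=\Phi^{-1}(e)\times_GS^1\,.$$
The Liouville form descends to a connection form with curvature $\omega$. Since $M$ is simply connected, this is the prequantization space $V$.

Choose $y\in\ol\Z_p$ with $\val y=\val(e(x)+y)=\tau$. This is possible because $\val e(x)\geq\tau$ and the residue field is infinite. For $x'=(x,y)$ we have
$$q_{x'}(\lambda,n)=q(\lambda)\,(-e(x)-y)^{-e(\lambda)-n}\,y^n\,.$$
This is always a unit. It equals $1$ on coroots, where $n=e(\lambda)=0$ and $q(\lambda)=1$. The value $y$ of the last weight is not a unit. So Theorem \ref{thm:criterion} applies, with $R$ the valuation ring of a finite extension of $\Q_p$ over which $x'$ is defined.
\end{proof}

\subsection{Bases not dominated by lines}

Choose a basis $D_1,\dots,D_\rho$ of $H^2(M;\Z)$ consisting of a basis of $H^2(N;\Z)$ and the Schubert divisors. We will use the parameter
\begin{equation}\label{eqn:parameter}
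q(A)=b^At^{e(A)}\,,\qquad b^A=\prod_lb_l^{D_l(A)}\,,
\end{equation}
where the $b_l$ are nonzero. For the toric factor we write the equations in the polynomial form
\begin{equation}\label{eqn:toric}
x^{\lambda_+}=b^\lambda t^{e(\lambda)}x^{\lambda_-}\qquad(\lambda=\lambda_+-\lambda_-\in\Lambda\,,\ e(\lambda)\geq0)\,,
\end{equation}
where $\lambda_\pm$ are the positive and negative parts of $\lambda$.

\begin{lemma}\label{lemma:degeneration}
Suppose that $x\in\Lambda\otimes\F$ satisfies \eqref{eqn:flag} and \eqref{eqn:toric}, where $\F$ is algebraically closed of any characteristic, $b_l\in\F^\times$ and $t\in\F$. If $t\neq0$, then $x$ is a solution. If $t=0$, then $x=0$.
\end{lemma}
\begin{proof}
The flag factors were treated above. For the toric factor and $t\neq0$, use a vector $\lambda\in\Lambda$ with positive entries to see that all $x_j\neq0$.

Let $t=0$ and $J=\{j\,|\,x_j\neq0\}$. There is a vertex $u$ of the polytope such that $\sum_{j\in J}\nu_j$ is a nonnegative integral combination of the conormals of the facets through $u$. This relation is a vector $\lambda\in\Lambda$ with $\lambda_+$ supported in $J$ and $e(\lambda)=\sum_{j\in J}\ell_j(u)$. By \eqref{eqn:toric}, $e(\lambda)$ cannot be positive. So all the facets in $J$ contain $u$, and their conormals are part of a lattice basis. Then $\sum x_j\nu_j=0$ forces $x=0$.
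\end{proof}

We need two published facts about flag manifolds. First, up to the signs of the $q_i$, the equations \eqref{eqn:flag} present the small quantum cohomology ring, with the $\sigma_i$ as Schubert divisors \cite{AS,CF}. Second, for positive quantum parameters there is a real point of its spectrum at which all Schubert classes are positive \cite{R}.

Take the $b_l$ to be real and algebraically independent. We choose them positive for the toric factor, and of the signs which make the quantum parameters positive for the flag factors. Let $\Bbbk$ be the algebraic closure of $\Q(b_1,\dots,b_\rho)$ in $\C$. The Puiseux series in $t$ over $\Bbbk\cap\R$ form a real closed field, in which $t$ is a positive infinitesimal.

\begin{lemma}\label{lemma:positive}
Over the Puiseux series with coefficients in $\Bbbk$, there is a solution $x$ with parameter \eqref{eqn:parameter} whose coordinates have positive order in $t$, and such that:
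\begin{enumerate}
\item $D(x)$ is real and positive for every toric or Schubert divisor $D$;
\item $\sigma_i(x)^{d_i}\geq|q_i|$ for every Schubert divisor $\sigma_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Tarski's transfer principle, the existence statements below, proved over $\R$, hold over our real closed field.

For the toric factor, extend $\lambda\mapsto b^\lambda$ to a positive character of $\Z^d$, with values $\hat b_j$ on the standard basis. The function $\sum_j\hat b_jt^{a_j}z^{\nu_j}$ attains a minimum over positive $z$. Its terms $x_j$ at the minimum form a solution. Comparing with the value at $z=t^u$, for a rational interior point $u$ of the polytope, shows that all $x_j$ have positive order.

For a flag factor, take the point at which all Schubert classes are positive. Their values form a positive eigenvector of the nonnegative matrix of quantum multiplication by $\sigma_i$. Hence $\sigma_i(x)$ is the spectral radius of this matrix. The spectral radius does not increase when we set $q_j=0$ for $j\neq i$. For these parameters, \eqref{eqn:flag} is satisfied by $P_j=y^{k_j}$ for $j\neq i$ and $P_i=y^{k_{i-1}}\wt P$, where $\wt P$ is any monic divisor of $y^{d_i}\mp q_i$ of the right degree. Choosing consecutive roots gives an eigenvalue of modulus at least $|q_i|^{1/d_i}$. This proves (ii). The coordinates have positive order because $\mathcal V$ is finite over the $q$-space and $x=0$ over $q=0$.
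\end{proof}

Let $\delta_l=b_l\,\partial/\partial b_l$, extended to the coefficient field and acting termwise on Puiseux series. For any solution $x$ and any derivation $\delta$, the equality $q_x=q$ gives
$$\sum_j\frac{\delta\chi_j(x)}{\chi_j(x)}\,\chi_j=\sum_l\delta\log\big(b_lt^{e_l}\big)\,D_l\,,\qquad\text{where }e=\sum_le_lD_l\,.$$
Evaluating both sides at $x$, we obtain
\begin{equation}\label{eqn:derivatives}
\delta_l\,c_1(x)=D_l(x)\,,\qquad t\partial_t\,c_1(x)=e(x)\,.
\end{equation}
Suppose that $c_1(x)=\kappa t^s+\cdots$ with $\kappa\neq0$ and $s>0$. Then $e(x)=s\kappa t^s+\cdots$. So $D_l(x)/e(x)$ has no pole at $t=0$, and its value there is
\begin{equation}\label{eqn:limit}
A_l=\frac{\delta_l\kappa}{s\kappa}\,.
\end{equation}
From now on, $x$ is the solution of Lemma \ref{lemma:positive}, and $\kappa,s,A_l$ refer to it.

\begin{lemma}\label{lemma:line}
If every $A_l$ is integral over $\Z[b_1^{\pm1},\dots,b_\rho^{\pm1}]$, then $M$ is dominated by lines.
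\end{lemma}
\begin{proof}
Expand $\kappa$, or any of its conjugates, as a Puiseux series in $b_j$ or in $b_j^{-1}$, with coefficients algebraic over the other variables. The derivation $\delta_l$ does not lower the order of such a series. By \eqref{eqn:limit}, the coefficients of the minimal polynomial of $A_l$ over $\Q(b)$ therefore have no pole at $b_j=0$ or $b_j=\infty$. They are Laurent polynomials over $\Z$, so they are integers. Thus $A_l$ is an algebraic integer. The expansion in $b_l$ shows that $sA_l$ is the order of $\kappa$, a rational number. So $A_l\in\Z$.

Define $A\in H_2(M;\Z)$ by $D_l(A)=A_l$. Then $D(A)$ is the value of $D(x)/e(x)$ at $t=0$ for every $D\in H^2(M;\Z)$. Hence $A$ is movable, $e(A)=1$ and $c_1(A)=1/s$.

The movable cone is generated by the Schubert curves and by the toric classes $B\in\Lambda$ with nonnegative entries. It remains to show that each generator $B$ satisfies $e(B)\geq s\,c_1(B)$, with equality only if $B$ is a multiple of $A$. Note that $0<D(x)\leq c_1(x)$ for toric and Schubert divisors, so $D(x)$ has order at least $s$.

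For a toric $B$, the inequality follows from $x^B=b^Bt^{e(B)}$. If equality holds, comparing leading coefficients gives $b^B=\prod_j(s\kappa\,\chi_j(A))^{B_j}$. Applying $\delta_l\log$, we get $B=s\,c_1(B)\,A$.

For a Schubert curve $B_i$, the inequality follows from Lemma \ref{lemma:positive}(ii). If equality holds, then $\sigma_i(x)$ has order exactly $s$, so $\sigma_i(A)\geq1$. Then $A-B_i$ is movable and $e(A-B_i)\leq0$, whence $A=B_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemma:line}, some $A_l$ is not integral over $\Z[b^{\pm1}]$. So some coefficient of its minimal polynomial is a reduced fraction $f/g$, where $g$ is not a unit of $\Z[b^{\pm1}]$. This ring is a Jacobson unique factorization domain, so it has a maximal ideal containing $g$ but not $f$. The residue field is finite, say of characteristic $p$.

Lift the residues of the $b_j$ to algebraically independent units in the valuation ring $\cO$ of a finite extension of $\Q_p$. Then $f/g\notin\cO$, so some root of the minimal polynomial is not in $\ol\Z_p$. We can therefore embed $\Bbbk$ in $\ol\Q_p$ so that
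$$b_j\in\cO^\times\text{ for all }j\,,\qquad A_l\notin\ol\Z_p\,.$$
The derivations $\delta_j$ extend to $\ol\Q_p$ as an abstract field.

Consider the ring $\cO[t,x]\subset\ol\Q_p[[t^{1/n}]]$ generated by $t$ and the coordinates of $x$, for a suitable $n$. By Lemma \ref{lemma:degeneration}, these coordinates are nilpotent modulo $t$. So the $t$-adic completion of the ring is finite over $\cO[[t]]$. It maps to $\ol\Q_p[[t^{1/n}]]$, and hence the coordinates of $x$ are integral over $\cO[[t]]$.

Let $x^{(1)}=x,\dots,x^{(m)}$ be the conjugates of $x$ over the fraction field of $\cO[[t]]$, taken in the algebraically closed field of Puiseux series over $\ol\Q_p$. They are solutions with the same parameter, and $c_1(x^{(k)})\neq0$. They have nonnegative order by integrality, and positive order by Lemma \ref{lemma:degeneration}. By \eqref{eqn:derivatives}, none of the series $D_l(x^{(k)})/e(x^{(k)})$ has a pole at $t=0$. Since $\cO[[t]]$ is normal,
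$$\mathcal N=\prod_ke(x^{(k)})\in\cO[[t]]\,,\qquad\prod_k\big(e(x^{(k)})\,y-D_l(x^{(k)})\big)\in\cO[[t]][y]\,.$$

Suppose that $\mathcal N$ is a power of $t$ times a unit of $\cO[[t]]$. Then the monic polynomial
$$\prod_k\big(y-D_l(x^{(k)})/e(x^{(k)})\big)$$
has coefficients in $\cO[[t]][t^{-1}]$. They have no pole, so they lie in $\cO[[t]]$. Setting $t=0$ shows that $A_l\in\ol\Z_p$, a contradiction.

By the Weierstrass preparation theorem, either $\mathcal N$ is divisible by a uniformizer of $\cO$, or it has a nonzero root of positive valuation. In both cases there is a nonzero $t_0\in\ol\Z_p$ with
$$\tau:=\val t_0>0\,,\qquad\val\mathcal N(t_0)\geq m\tau\,.$$
In the first case any $t_0$ of sufficiently small positive valuation will do.

Extend the evaluation map $\cO[[t]]\to\ol\Z_p$, $t\mapsto t_0$, to the integral extension generated by all the $x^{(k)}$. By Lemma \ref{lemma:degeneration}, their images are solutions, with $\val\circ\,q=\tau e$. At least one of them satisfies $\val e(x)\geq\tau$, and so it is good. Proposition \ref{prop:good} completes the proof.
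\end{proof}

\subsection{Monotone bases}\label{ss:monotone}

The remaining case is that of a single Grassmannian, for which we need an arithmetic fact.

\begin{lemma}\label{lemma:roots}
Let $2\leq k\leq n/2$, with $n$ even if $k=2$. Then there are $k$ distinct $n$-th roots of unity whose sum is not a unit in the ring of algebraic integers.
\end{lemma}
\begin{proof}
If $g=\gcd(k,n)>1$, a union of $k/g$ cosets of the group of $g$-th roots of unity has sum zero. So assume that $\gcd(k,n)=1$, and hence $3\leq k<n/2$. Put
$$\theta=\pi/n\,,\qquad\zeta=e^{2i\theta}\,,\qquad u=1+\zeta+\dots+\zeta^{k-2}+\zeta^k\,.$$
Suppose that $u$ is a unit. Then $u/\ol u$ is an algebraic integer all of whose conjugates have modulus $1$. By Kronecker's theorem it is a root of unity in $\Q(\zeta)$, so its order divides $2n$. Thus $\arg u\in\frac\theta2\Z$. On the other hand,
$$e^{-i(k-1)\theta}u=\frac{\sin k\theta\cos2\theta}{\sin\theta}+2i\sin\theta\cos k\theta\,.$$
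The argument $\varphi$ of this number satisfies $\tan\varphi=\tan\theta\tan2\theta/\tan k\theta$, and so $0<\varphi<\theta$. Hence $\varphi=\theta/2$, that is,
$$\frac{\tan2\theta}{\tan k\theta}=\frac{1-\tan^2(\theta/2)}2\,.$$
For $k\geq4$ the left-hand side is at most $\frac12(1-\tan^22\theta)$, which is too small. For $k=3$, put $c=\cos\theta$. The equation becomes $2c(4c^2-3)(1+c)=(2c^2-1)(4c^2-1)$, or $\cos3\theta=\frac12$. Then $n=9$, contrary to $\gcd(k,n)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
The implication (i)$\Rightarrow$(ii) is \cite[Theorem 1.28]{BZ}.

We turn to (ii)$\Rightarrow$(iii). The primitive bundle over $\C P^n$ is the standard sphere, which is not orderable \cite{EKP}. For $n\geq2$, the Pl\"ucker embedding of $\Gr_2(\C^{2n+1})$ has positive dual defect, namely $2$. Biran and Jerby \cite{BJ} proved that, in a projective manifold of positive dual defect, the complement of a smooth hyperplane section is a subcritical Stein manifold. Hedicke and Shelukhin \cite[Section 1]{HS} proved that the prequantization space of a line bundle providing such a subcritical polarization is not orderable.

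For (iii)$\Rightarrow$(i), Theorem \ref{thm:main} and Remark \ref{rem:cases} leave only the case where $b_2(M)=1$ and $e$ is primitive. Then $M=\Gr_k(\C^n)$ and $e=\sigma_1$, and we may assume $k\leq n/2$. By (iii), Lemma \ref{lemma:roots} applies. So there are distinct $n$-th roots of unity $\zeta_1,\dots,\zeta_k$, a prime $p$, and an embedding into $\ol\Q_p$ for which $\val\sum\zeta_a>0$.

For nonzero $y\in\ol\Z_p$, the point $x=y\,(\zeta_1,\dots,\zeta_k)$ is a solution with $q_1=y^n$. If $\val y$ is positive and small enough, then
$$\val e(x)=\val y+\val\textstyle\sum\zeta_a\geq n\val y=\val q_1\,.$$
Thus $x$ is good, and Proposition \ref{prop:good} gives the quasi-morphism.
\end{proof}

\end{document}
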